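\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Amp}{\mathscr{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Res}[1]{\textup{(R$_{#1}$)}}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title{Witt vectors and the connectedness principle}
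\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020\,\emph{Mathematics Subject Classification}.
14E30, 14G17 (primary); 14F17, 14F30 (secondary)}

\begin{document}

\begin{abstract}
For a log Fano pair in characteristic $p>0$ which is not klt we show that a log resolution and its non-klt locus have the same rational Witt vector cohomology. A relative form of this gives the Koll\'ar--Shokurov connectedness principle, inversion of adjunction for plt pairs, and the rational acyclicity of dual complexes of klt singularities. The results are unconditional for threefolds in every characteristic, and hold in all dimensions under resolution of singularities. The minimal model program is not used.
\end{abstract}

\maketitle

\section{Introduction}

Shokurov and Koll\'ar discovered that the locus where a log Fano pair fails to be klt is connected \cite{Sho92}, \cite[Thm.~17.4]{Kol92}. This connectedness principle has become a standard tool of birational geometry. It underlies inversion of adjunction, and it is the first of a series of acyclicity statements for dual complexes \cite{dFKX17}. In characteristic $0$ it follows at once from Nadel vanishing for the multiplier ideal.

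In characteristic $p>0$ Nadel vanishing fails, and so do some of its consequences, for example the normality of plt centres \cite{CT19}. The connectedness principle is still expected to hold, but beyond surfaces the known proofs rely on the minimal model program. For threefolds with $p>5$ it is due to Birkar in the birational case \cite{Bir16} and to Nakamura--Tanaka in general \cite{NT20}, with further results in \cite{Nkm21,FW24}. Hacon--Witaszek used special cases of the program to study plt centres and klt singularities of threefolds in small characteristic \cite{HW22} and, under resolution of singularities, of fourfolds with $p>5$ \cite{HW23}. In higher dimension flips are not known to exist. To our knowledge the principle has remained open there, even if one grants resolution of singularities.

We use a fact which also underlies the work of Ertl--Miller \cite{EM19}. Frobenius becomes invertible on Witt sheaves after inverting $p$. These sheaves therefore ignore nilpotents and inseparability, and satisfy descent for the h-topology. We need this for Witt forms of degree $0$, where descent holds in all cohomological degrees by \cite{BBE07,BS17}. It allows us to replace the multiplier scheme by its reduction and to assemble the latter from smooth pieces, one at a time. Each piece is then treated by induction on the dimension.

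Write $\HH^i(X)=H^i(X,W\OO_X)\otimes\QQ$, and let \Res{n} denote embedded resolution of singularities in dimension at most $n$, as stated in Section~\ref{ss:res}. It is a theorem for $n\leqslant3$ and every $p$. All varieties are projective over an algebraically closed field of characteristic $p$.

\begin{theorem*}[Thm.~\ref{thm:main}, Cor.~\ref{cor:conn}]
Assume \Res{n}. Let $(X,\Delta)$ be a pair of dimension $n$ and $f\colon X\to T$ a morphism with $f_*\OO_X=\OO_T$ such that $-(K_X+\Delta)$ is $f$-nef and $f$-big. Let $t$ be a closed point in the image of $\Nklt(X,\Delta)$. On a log resolution adapted to $t$, let $E$ be the fibre over $t$ and $N$ the non-klt divisor. Then
$$
\HH^i(E)\xrightarrow{\ \sim\ }\HH^i(E\cap N)\quad\text{for all }i\geqslant0 .
$$
In particular, $\Nklt(X,\Delta)\cap f^{-1}(t)$ is connected.
\end{theorem*}

The closest earlier result is the Witt Nadel vanishing theorem for threefolds with $p>5$ \cite{NT20}. We stress that for $n\geqslant4$ our theorem is conditional on resolution. Moreover, unlike \cite{NT20}, it concerns the cohomology of the resolution and needs a non-empty non-klt locus. It does not prove that klt singularities are Witt-rational (see Remark~\ref{rem:klt}).

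The induction forces us to allow boundaries $\Theta$ with negative coefficients. Let $D(\Theta)$ be the divisor one has to add to $\Theta$ in order to truncate its coefficients to $[0,1]$. The condition which replaces effectivity is that $D(\Theta)$ is not pseudo-effective. It passes to boundary components by the following extension theorem, which does not use resolution.

\begin{theorem*}[Thm.~\ref{thm:ext}]
Let $Y$ be smooth, let $\Theta$ have simple normal crossing support, and let $-(K_Y+\Theta)$ be ample. If $S$ is a component of coefficient $1$ and $D(\Theta)|_S$ is pseudo-effective, then so is $D(\Theta)$.
\end{theorem*}

The method of proof also gives a non-vanishing theorem for adjoint divisors, which we establish in Section~\ref{sec:nv}. In Section~\ref{sec:main} we use it to enlarge $N$, without changing its cohomology, until it supports a big and semi-ample divisor. At that point a vanishing theorem of Baudin \cite{Bau25} applies. We end with consequences for plt centres, dual complexes and rational points.

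\subsection*{Acknowledgements}
Several ideas are borrowed from elsewhere. Adding non-klt components one at a time, with an extension theorem to control each step, is the strategy of Hacon--McKernan \cite{HM07}, which builds on \cite{Siu98}. Lifting sections by the Frobenius trace follows Schwede \cite{Sch14}. The lattice argument in Section~\ref{sec:lift} is modelled on Shokurov's saturation \cite{Sho03} and on the Diophantine arguments of \cite{Pau12,CL12}. The fibration in Section~\ref{ss:fib} is an analogue of the reduction maps of \cite{BCE02,Leh15}. For nef adjoint divisors in characteristic $p$ such maps were used in \cite{CTX15}.

\section{Preliminaries and notation}

We fix an algebraically closed field $k$ of characteristic $p>0$. Our results can be checked after extending $k$, so we take it to be uncountable. Varieties are integral and projective. Divisors have real coefficients unless we say otherwise, and snc stands for simple normal crossing. On a point the zero divisor counts as ample and as pseudo-effective.

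\subsection{Pairs and resolutions}\label{ss:res}

For a divisor $\Theta=\sum\theta_iE_i$ let $\bar\theta_i$ be the point of $[0,1]$ nearest to $\theta_i$. We put
$$
\overline\Theta=\sum\bar\theta_iE_i,\qquad
\Theta^-=\sum_{\theta_i<0}|\theta_i|E_i,\qquad
\Theta^\sharp=\sum_{\theta_i>1}(\theta_i-1)E_i,
$$
$$
N(\Theta)=\sum_{\theta_i\geqslant1}E_i,\qquad
D(\Theta)=\overline\Theta-\Theta=\Theta^--\Theta^\sharp .
$$

\begin{definition}
A {\bf Fano subpair} $(Z,\Theta)$ consists of a smooth variety $Z$ and a divisor $\Theta$ with snc support such that $-(K_Z+\Theta)$ is ample.
\end{definition}

If $S$ is a component of coefficient $1$ and $\Theta_S=(\Theta-S)|_S$, then $(S,\Theta_S)$ is again a Fano subpair and $D(\Theta_S)=D(\Theta)|_S$.

A {\bf pair} $(X,\Delta)$ is a normal variety with an effective divisor such that $K_X+\Delta$ is $\RR$-Cartier. A log resolution is a birational morphism $\pi\colon Y\to X$ with $Y$ smooth such that the exceptional divisors and the strict transform of $\Delta$ together have snc support. We write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$, so that $\Nklt(X,\Delta)=\pi(N(\Delta_Y))$.

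A blow-up of a smooth variety with an snc boundary is {\bf permissible} if its centre is smooth and irreducible and has normal crossings with the boundary. The new boundary consists of the total transform and the exceptional divisor. By \Res{n} we mean that the following holds in dimension at most $n$, over all algebraically closed fields of characteristic $p$.
\begin{enumerate}
\item Every variety receives a birational morphism from a smooth variety.
\item Given a divisor on a smooth variety with an snc boundary, there is a sequence of permissible blow-ups after which its total transform and the boundary together have snc support.
\end{enumerate}
For $n\leqslant3$ these statements are proved in \cite{CP09} and \cite{CJS20}.

\subsection{Positivity of divisors}\label{ss:sigma}

Fujita's theorem \cite{Fuj83} says that for a coherent sheaf $\mathscr F$ there is an ample divisor $H$ such that $\mathscr F(L)$ has no higher cohomology whenever $L$ is Cartier and $L-H$ is nef. We use the words {\bf sufficiently ample} in this sense. For example, multiplication of the sections of two sufficiently ample divisors is surjective.

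For a pseudo-effective divisor $D$ on a smooth variety we denote by $D=P_\sigma(D)+N_\sigma(D)$, $N_\sigma(D)=\sum\sigma_E(D)E$, Nakayama's decomposition. We need the following properties from \cite[Ch.~III]{Nak04}. Their proofs do not depend on the characteristic, cf.\ \cite{Mus13}.
\begin{enumerate}
\item[($\sigma$1)] The function $\sigma_E$ is homogeneous, convex and lower semicontinuous on the pseudo-effective cone. It vanishes on effective divisors not containing $E$.
\item[($\sigma$2)] The divisor $P_\sigma(D)$ and its restriction to any prime divisor are pseudo-effective.
\item[($\sigma$3)] If $H$ is nef and big, then $P_\sigma(D+\varepsilon H)\to P_\sigma(D)$ as $\varepsilon\to0$. If $D$ is big, then $P_\sigma(D)$ is the limit of $1/m$ times the mobile part of $|\lfloor mD\rfloor|$.
\item[($\sigma$4)] If $\pi$ is a birational morphism to a normal variety, $L$ is $\RR$-Cartier and pseudo-effective, and $F\geqslant0$ is exceptional, then $N_\sigma(\pi^*L+F)=N_\sigma(\pi^*L)+F$.
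\end{enumerate}

\subsection{Witt vector cohomology}

Let $U$ be an open subscheme of a proper $k$-scheme $X$, and let $I$ be an ideal defining its complement. Put $\HH^i_c(U)=H^i(X,WI)\otimes\QQ$. The ideal $I$ may be replaced by its radical, because $FV=VF=p$. We use the following facts.
\begin{enumerate}
\item[(W1)] The groups $\HH^*_c(U)$ depend only on $U$. They are contravariant for proper maps, and there is a long exact sequence for a closed subset and its complement \cite[\S2]{BBE07}. This is the form in which h-descent enters.
\item[(W2)] The group $\HH^i_c(U)$ is the part of slope $<1$ of rigid cohomology with compact support \cite[Thm.~1.1]{BBE07}. In particular, $\HH^*_c(U\times\mathbf A^1)=0$.
\item[(W3)] If $Z$ is a smooth variety and $M$ is an effective, big and semi-ample integral divisor, then $\HH^i_c(Z\setminus\Supp M)=0$ for $i<\dim Z$ \cite[Thm.~B]{Bau25}.
\end{enumerate}

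\begin{lemma}\label{lem:top}
Let $(Z,\Theta)$ be a Fano subpair of dimension $n$ such that $D(\Theta)$ is not pseudo-effective. Then $\HH^n_c(Z\setminus N(\Theta))=0$.
\end{lemma}
\begin{proof}
Put $N=N(\Theta)$ and $I=\OO_Z(-N)$. The divisor $D(\Theta)$ is the sum of $K_Z+N$, an effective divisor and an ample divisor. Hence $K_Z+N$ has no sections, and $H^n(Z,I)=0$ by duality. The sheaf $W_mI$ is a successive extension of copies of $I$, so $H^n(Z,W_mI)=0$. All cohomology groups of $W_mI$ have finite length, and we may pass to the limit.
\end{proof}

\begin{lemma}\label{lem:blowup}
Let $\pi\colon Z'\to Z$ be a permissible blow-up, let $\Theta$ be supported on the boundary, and write $K_{Z'}+\Theta'=\pi^*(K_Z+\Theta)$. For every closed subset $E\subset Z$ one has
$$
\HH^*_c(E\setminus N(\Theta))\cong\HH^*_c(\pi^{-1}E\setminus N(\Theta')).
$$
\end{lemma}
\begin{proof}
Let the centre $C$ have codimension $c\geqslant 2$, and let $j$ be the number of components of $N=N(\Theta)$ containing it. The exceptional divisor $F$ has coefficient $\sum_{E_i\supset C}\theta_i-(c-1)$. This is $<1$ if $j=0$, and $\geqslant1$ if $j=c$.

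If $j=0$, then $N(\Theta')=\pi^{-1}N$. The map $\pi$ is a projective bundle over $C$ and an isomorphism elsewhere, so the claim follows from (W1) and (W2).

If $j>0$, then $E\setminus N$ is an open subset of $\pi^{-1}E\setminus N(\Theta')$, and it is everything if $F\subset N(\Theta')$. Otherwise $j<c$, and the complement is a Zariski locally trivial bundle with fibre $\mathbf G_m^{j-1}\times\mathbf A^{c-j}$. Its cohomology vanishes by (W1) and (W2).
\end{proof}

\section{Lifting sections without resolution of singularities}\label{sec:lift}

In this section $Y$ is a smooth variety, $S\subset Y$ a smooth prime divisor, $E_S$ a reduced snc divisor on $S$, and $A$ an ample divisor on $Y$. We study the cone of divisors whose sections lift from $S$ to $Y$, and show that Frobenius constrains its supporting hyperplanes.

Let $\Lambda_Y$ be a finitely generated group of integral divisors on $Y$ whose real span contains $K_Y+S$ and $A$. Let $\Lambda_S$ be the group generated by finitely many prime divisors of $S$, including the components of $E_S$. We put
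$$
\Lambda=\Lambda_Y\oplus\Lambda_S,\qquad
\Amp=\{(L,R)\in\Lambda_\RR\mid L|_S-R\text{ is ample}\},\qquad
\xi=(-K_Y-S-A,\,E_S).
$$

\begin{definition}
Let $(L,R)\in\Lambda_\QQ$ with $R\geqslant0$. We call $(L,R)$ {\bf free} if, for some $m>0$, the restriction to $S$ of the base ideal of $|mL|$ contains $\OO_S(-mR)$. We call it {\bf liftable} if it lies in $\Amp$ and, for all sufficiently divisible $m$, every section of $mL|_S$ vanishing on $mR$ lifts to $Y$.
\end{definition}

Liftable points are free. So are the points $(0,R)$ with $R\geqslant0$, the points $(L,0)$ with $L$ ample, and the points $(L,L|_S)$ with $L$ effective and not containing $S$.

\begin{lemma}\label{lem:add}
The sum of a liftable point and a free point is liftable, provided it lies in $\Amp$.
\end{lemma}
\begin{proof}
Let $(L,R)$ be liftable and $(L',R')$ free, and put $M=L|_S-R$. After scaling, both definitions hold for all $m\geqslant1$. Let $V\subset H^0(S,L'|_S)$ be the space of sections which lift, and $\widetilde S\subset S\times\mathbf P(V)$ the graph of the associated rational map. By Serre vanishing, $H^0(S,mM)\otimes\operatorname{Sym}^mV$ surjects onto the sections of $\OO(mM)\boxtimes\OO(m)$ on $\widetilde S$ for $m\gg0$. These include all sections of $m(M+L'|_S-R')$, which therefore lift.
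\end{proof}

Let $\Pi$ be the interior of the closure of the set of liftable points. By the lemma it is an open convex cone in $\Amp$, and its rational points are liftable. It is not empty, since by Serre vanishing it contains $(A,R)$ for every small $R$ with positive coefficients.

\begin{lemma}\label{lem:frob}
Let $x=(L,R)\in\Lambda$ be such that $L|_S-R$ is sufficiently ample. If $x+\xi\in\Pi$, then $x$ is liftable.
\end{lemma}
\begin{proof}
All coefficients of $R+E_S$ are positive and $R$ is integral, so $R\geqslant0$. Choose a rational point $(L',R')\in\Pi$ near $x+\xi$ such that $L-K_Y-S-L'$ is ample and every coefficient of $R'$ is strictly smaller than that of $R+E_S$. Fix a sufficiently divisible $m_0$. For a large power $q$ of $p$, let $m\leqslant q$ be the largest multiple of $m_0$ and write
$$
L_q:=K_Y+S+q(L-K_Y-S)=mL'+C_q .
$$
The class $C_q/q$ converges to an ample class. Hence for $q\gg0$ all sections of $C_q|_S$ lift, and the products of these with the sections of $m(L'|_S-R')$ span $H^0(S,L_q|_S-mR')$. We also have $mR'\leqslant qR+(q-1)E_S$. It follows that all sections of
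$$
L_q|_S-qR-(q-1)E_S=K_S+E_S+qG,\qquad G:=L|_S-R-K_S-E_S,
$$
lift to $Y$.

The iterated Frobenius trace $H^0(Y,L_q)\to H^0(Y,L)$ is compatible with the trace on $S$. The latter induces
\begin{equation}\label{eq:trace}
H^0(S,K_S+E_S+qG)\longrightarrow H^0(S,K_S+E_S+G)=H^0(S,L|_S-R).
\end{equation}
As $E_S$ is snc, the map $F_*\omega_S(E_S)\to\omega_S(E_S)$ is surjective. If $G$ is sufficiently ample, its kernel twisted by $p^iG$ has no $H^1$ for any $i\geqslant0$. Then \eqref{eq:trace} is surjective for every $q$, and all sections of $L|_S-R$ lift. We may take this divisor to be very ample, so the same holds for its large multiples.
\end{proof}

\begin{proposition}\label{prop:key}
Let $d\in\overline\Amp\setminus\overline\Pi$. There is a linear form $h$ on $\Lambda_\RR$ with the following properties.
\begin{enumerate}
\item $h(d)<0$, and $h\geqslant0$ on free points.
\item $h(\xi)\leqslant h(x)$ for every $x\in\Lambda$ with $h(x)>0$.
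\end{enumerate}
\end{proposition}
\begin{proof}
The points of $\partial\Pi$ lying on an open segment from $d$ to a point of $\Pi$ form a non-empty open subset of $\partial\Pi$, and they belong to $\Amp$. A convex function is differentiable almost everywhere, so one of these points, say $x_0$, has a unique supporting hyperplane $\{h=0\}$. We normalise by $h>0$ on $\Pi$. Then $h(d)<0$.

Let $w$ be free and let $s>0$ be small and rational. By Lemma~\ref{lem:add} we have $h(x+sw)\geqslant0$ for all rational $x\in\Pi$ near $x_0$. Letting $x$ tend to $x_0$ proves (i).

Suppose that $0<h(x)<h(\xi)$ for some $x\in\Lambda$. By Dirichlet's theorem there are $y_j\in\Lambda$ and $a_j\to\infty$ with $y_j-a_jx_0\to0$. The tangent cone of $\Pi$ at $x_0$ is the half-space $\{h\geqslant0\}$, and $h(\xi-x)>0$. Hence $y_j-x+\xi\in\Pi$ for $j\gg0$. Since $x_0\in\Amp$, Lemma~\ref{lem:frob} applies and shows that $y_j-x$ is liftable. This contradicts $h(y_j-x)\to-h(x)<0$.
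\end{proof}

Note that $h(L,0)\geqslant0$ for nef $L$. In particular, $h(L,0)$ depends only on the numerical class of $L$.

\begin{theorem}\label{thm:ext}
Let $\Theta$ be a divisor on $Y$ in which $S$ has coefficient $1$. Assume that its support is snc near $S$ and that $-(K_Y+\Theta)$ is ample. If $D(\Theta)|_S$ is pseudo-effective, then $D(\Theta)$ is pseudo-effective and $\sigma_S(D(\Theta))=0$.
\end{theorem}
\begin{proof}
Write $\Theta=S+\sum\theta_iE_i$, $D=D(\Theta)$, $A=-(K_Y+\Theta)$ and $E_S=\sum E_i|_S$. Fix $\varepsilon>0$. There is an effective divisor $U$ on $S$ such that $(D+\varepsilon A)|_S-U$ is ample. Choose $\Lambda$ so as to contain the components of all these divisors. By ($\sigma$1) it suffices to prove that $d=(D+\varepsilon A,U)$ lies in $\overline\Pi$.

If not, take $h$ as in Proposition~\ref{prop:key} and put
$$
\mu_i=h(0,E_i|_S)\geqslant0,\qquad \nu_i=h(E_i,E_i|_S)\geqslant0 .
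$$
Then $h(\xi)=\sum\theta_i(\nu_i-\mu_i)+\sum\mu_i$, and
\begin{equation}\label{eq:hD}
0>h(d)\geqslant h(D,0)=\sum(\bar\theta_i-\theta_i)(\nu_i-\mu_i)
=\sum\bigl(\bar\theta_i\nu_i+(1-\bar\theta_i)\mu_i\bigr)-h(\xi).
\end{equation}
Suppose that $\theta_i>1$ and $\nu_i>0$ for some $i$. Then the last sum is at least $\nu_i$, and $\nu_i\geqslant h(\xi)$ by Proposition~\ref{prop:key}(ii). This contradicts \eqref{eq:hD}. In the same way we cannot have $\theta_i<0$ and $\mu_i>0$. But then every term $(\bar\theta_i-\theta_i)(\nu_i-\mu_i)$ is non-negative, which again contradicts \eqref{eq:hD}.
\end{proof}

\section{Non-vanishing assuming resolution of singularities}\label{sec:nv}

The aim of this section is to show that a pseudo-effective adjoint divisor is numerically effective. Its counterpart in characteristic $0$ is \cite[Thm.~D]{BCHM10}. We first descend the positive part of the divisor to the base of a fibration. Then we use Proposition~\ref{prop:key} to show that it is big there.

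Throughout we assume \Res{n}. Let $Z$ be a smooth variety of dimension $n$, $D$ a pseudo-effective divisor and $H$ a very ample divisor on $Z$.

\subsection{The numerically trivial fibration}\label{ss:fib}

Fix a countable algebraically closed subfield $k_0\subset k$ over which these data are defined. A subvariety is {\bf generic} if it lies in no proper closed subset defined over $k_0$. We say {\bf very general} if $k_0$ is replaced by a countable field of definition of everything chosen so far. A {\bf model} is a birational morphism $\pi\colon Z'\to Z$ defined over $k_0$ with $Z'$ smooth.

Let $M_i$ be $1/m_i$ times the mobile part of $|\lfloor m_i(D+H/i)\rfloor|$, regarded as a semi-ample divisor on a blow-up of $Z$. We intersect it with generic subvarieties by taking strict transforms. Let $M_{i,Z'}$ be its birational transform on a model $Z'$. There are only countably many models. By ($\sigma$3), once the $m_i$ are sufficiently divisible, we have
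\begin{equation}\label{eq:approx}
M_{i,Z'}\longrightarrow P_\sigma(\pi^*D)\quad\text{in }N^1(Z')_\RR\text{ for every model }Z'.
\end{equation}

\begin{lemma}\label{lem:adapted}
For a generic curve $C$ there is a model on which, and on all higher models, the strict transform of $C$ misses every closed subset of codimension $2$ defined over $k_0$. On these models
$$
M\cdot C:=\lim_i M_i\cdot C=P_\sigma(\pi^*D)\cdot C .
$$
\end{lemma}
\begin{proof}
Write the normalisation of $C$ as the geometric generic fibre of a family of curves over $k_0$ with normal total space $\mathscr C$. The map $\mathscr C\to Z$ is dominant. Only finitely many prime divisors of $\mathscr C$ have image of codimension at least $2$, and each of them induces a divisorial valuation of $k_0(Z)$. Any model on which these valuations appear as divisors has the first property. On it $M_i\cdot C=M_{i,Z'}\cdot C$, and \eqref{eq:approx} applies.
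\end{proof}

We call a generic subvariety $V$ {\bf trivial} if it is a point or if $M_i\cdot H^{\dim V-1}\cdot V\to0$. It is equivalent to ask that $M\cdot C=0$ for a very general complete intersection curve $C\subset V$, or for all generic curves $C\subset V$. Indeed, every curve is a component of a complete intersection, and $M_i$ and $H$ are semi-ample.

\begin{lemma}\label{lem:hodge}
Let $\mathscr V$ be a variety with a surjection to a curve $B$ and a morphism to $Z$ with generic image. Assume that the components of very general fibres have trivial image. Then there is a constant $c$ such that $M\cdot C=c\deg(C/B)$ for all curves $C\subset\mathscr V$ with generic image.
\end{lemma}
\begin{proof}
We may assume $\dim\mathscr V\geqslant2$. It suffices to compare two curves $C_1,C_2$ of which the first dominates $B$. They lie on an irreducible surface. After resolving it and taking the Stein factorisation, we may assume that $\mathscr V$ is a smooth surface and that the fibres are connected. Let $\Phi$ be a very general fibre. Choose a model $Z'$ as in Lemma~\ref{lem:adapted} for $C_1,C_2$ and $\Phi$, and blow up $\mathscr V$ so that it maps to $Z'$.

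Pull the linear system $m_iM_{i,Z'}$ back to $\mathscr V$, and let $m_iX_i$ be the mobile part of the result. The fixed part misses our three curves. The classes $X_i$ are nef and bounded, and any limit $X$ satisfies $X\cdot C_j=M\cdot C_j$ and $X\cdot\Phi=0$. By the Hodge index theorem $X$ is proportional to $\Phi$.
\end{proof}

\begin{proposition}\label{prop:fib}
There is a dominant rational map $f\colon Z\dashrightarrow T$ defined over $k_0$ whose fibres over generic points are irreducible and trivial, and which contracts every trivial curve.
\end{proposition}
\begin{proof}
Let $V$ be a trivial subvariety of maximal dimension, defined over a countable algebraically closed field $k_1\supset k_0$. Let $y\in V$ be generic over $k_1$. We claim that $V$ contains every trivial subvariety $V'$ through $y$.

Spread out $(y,V')$ to a family $\mathscr V\to\mathscr M$ of pointed subvarieties of $Z$ over a $k_1$-variety $\mathscr M$. The fibres over points generic over $k_1$ are conjugate to $V'$, hence trivial. The marked section maps onto $V$. The image $V''$ of $\mathscr V$ in $Z$ contains $V$ and $V'$. A very general complete intersection curve in $V''$ is the image of a curve in $\mathscr V$ through a point generic over $k_1$. If this curve lies in a fibre, it has degree $0$. Otherwise it dominates a curve $B\subset\mathscr M$, and Lemma~\ref{lem:hodge} for the family over $B$ compares it with the marked section, which has degree $0$. So $V''$ is trivial, and $V''=V$ by maximality. This proves the claim.

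All generic points of $Z$ are conjugate under $\operatorname{Aut}(k/k_0)$. Hence through each generic point $z$ there is a largest trivial subvariety $V_z$, of dimension $\dim V$. By uniqueness its Chow point is defined over a purely inseparable extension of $k_0(z)$. A Frobenius power of this point defines $f$. Two generic points have the same image exactly when they lie on the same $V_z$, which gives the assertions.
\end{proof}

Passing to a model and replacing $D$ by $\pi^*D+F$, with $F\geqslant0$ exceptional, does not change the numbers $M\cdot C$, by ($\sigma$4). From now on we may therefore assume that $f$ is a morphism and that $T$ is smooth. Put $e=\dim T$. If $e=0$, then $P_\sigma(D)\cdot H^{n-1}=0$ and so $P_\sigma(D)\equiv0$.

Suppose that $e>0$, and let $H_T$ be very ample on $T$. Fix a generic subvariety $T'\subset Z$ which is generically finite over $T$, of degree $r$. After flattening we can take the norm of $M_i|_{T'}$, which is a semi-ample divisor on a normal blow-up of $T$. Denote by $\Gamma_i$ this norm divided by $r$, and by $Q_i$ the birational transform of $f^*\Gamma_i$ on $Z$.

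\begin{lemma}\label{lem:descend}
The divisors $\Gamma_i$ have the following properties.
\begin{enumerate}
\item For every curve $C\subset T$ through a very general point, $\lim\Gamma_i\cdot C$ exists and is positive.
\item $Q_i\to P_\sigma(D)$ in $N^1(Z)_\RR$.
\item $\Gamma_i^e\geqslant r^{-e-1}M_i^e\cdot T'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hodge} to the component of $f^{-1}(C)$ dominating $C$. The resulting constant is positive, since $f$ contracts all trivial curves. By the projection formula for $T'\to T$ it equals $\lim\Gamma_i\cdot C$. This proves (i).

It follows that $Q_i\cdot\gamma\to M\cdot\gamma=P_\sigma(D)\cdot\gamma$ for a very general complete intersection $\gamma$ of $n-1$ very ample divisors. By the Hodge index theorem such curves span $N_1(Z)_\RR$, whence (ii).

Finally, the pull-back of the norm of an effective divisor contains that divisor. Comparing volumes gives (iii).
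\end{proof}

\begin{lemma}\label{lem:sesh}
There are a number $\lambda\geqslant0$ and a big semi-ample $\QQ$-divisor $\Gamma$ on a blow-up of $T$ with the following properties.
\begin{enumerate}
\item For some $m$, the system $|m\Gamma|$ separates $m(e+2)$-jets on a dense open subset.
\item The birational transform $Q$ of $f^*\Gamma$ on $Z$ is as close to $\lambda P_\sigma(D)$ in $N^1(Z)_\RR$ as we please.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a small rational $\varepsilon>0$ and a very general point $t\in T$, and put $s=e+3$. Suppose we are given finitely many subvarieties $V\ni t$ of dimension $j>0$. By Lemma~\ref{lem:descend}(i) there is an integer $\lambda_j$ such that $L_j=\varepsilon H_T+\lambda_j\Gamma_i$ satisfies
$$
L_j^j\cdot V>s^j\mult_tV
$$
for all these $V$ and all large $i$. Take $i$ so large that $\lambda_j(Q_i-P_\sigma(D))$ has norm at most $\varepsilon$.

By asymptotic Riemann--Roch, some multiple $mL_j$ has a non-zero section on each $V$ which lies in $\m_t^{ms}$. A curve $C\subset V$ through $t$ either satisfies $L_j\cdot C\geqslant s\mult_tC$ or lies in the zero locus of this section. We continue with the components through $t$ of these zero loci.

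Starting from $V=T$, we obtain $\Gamma=\sum_{j=1}^eL_j$ with $\Gamma\cdot C\geqslant s\mult_tC$ for all curves through $t$. It satisfies (ii) with $\lambda=\sum\lambda_j$. The ample model of $\Gamma$ is isomorphic to $T$ near $t$, and the Seshadri constant at $t$ is at least $e+3$. Since the Seshadri constant measures asymptotic separation of jets \cite[Thm.~5.1.17]{Laz04}, we get (i).
\end{proof}

\subsection{Adjoint divisors}

\begin{theorem}\label{thm:nv}
Assume \Res{n}. Let $Z$ be a smooth variety of dimension $n$, let $\Delta$ have snc support and coefficients in $[0,1]$, and let $A$ be ample. If $D=K_Z+\Delta+A$ is pseudo-effective, then it is numerically equivalent to an effective divisor.
\end{theorem}
\begin{proof}
Moving a small multiple of $\Delta$ into $A$, we make its coefficients smaller than $1$. On a log resolution, the pull-back of $D$ plus a suitable effective exceptional divisor is then again of the given form. So we may assume that $f\colon Z\to T$ is a morphism as above. We may also assume $e>0$, since otherwise $D\equiv N_\sigma(D)$.

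Take $\lambda,\Gamma,Q,m$ from Lemma~\ref{lem:sesh} such that $A+\lambda P_\sigma(D)-Q$ is ample. Let $Y$ be the blow-up of $Z\times T$ along the graph of $f$, with projections $p_1,p_2$ and exceptional divisor $S$. (If $e=1$, then $S$ is the graph.) Thus $S=\mathbf P(f^*\Omega_T)$ is a projective bundle over $Z$, and
$$
K_Y+S=p_1^*K_Z+p_2^*K_T+eS .
$$
Put $E_S=p_1^*(\Supp\Delta)|_S$.

Over a small affine open subset $T^\circ\subset T$, consider the elements of $H^0(m\Gamma)\otimes\OO(T^\circ)$ vanishing to order $m(e+2)$ along the diagonal. Their leading terms generate $\operatorname{Sym}^{m(e+2)}\Omega_{T^\circ}$. Take finitely many of them, clear denominators and pull back to $Y$. We find an ample divisor $H_1$ on $T$ and an effective divisor $R$ on $S$, pulled back from $T$, such that
$$
(X,R)\text{ is free},\qquad X:=p_1^*Q+p_2^*H_1-(e+2)S .
$$
Choose an ample divisor $H_2$ on $T$ such that $H_2-K_T-H_T-H_1$ and $(p_2^*H_2-S)|_S-R$ are nef. Fix a very general point $z\in T'$ and put $t=f(z)$. As $z$ is generic in $Z$, it lies outside the augmented base locus of every big class.

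\smallskip
\emph{Step 1: lifting from $S$.} Fix $i\geqslant1$ and $0<\delta<1/i$. Choose an effective divisor
$$
P\equiv D+\lambda P_\sigma(D)+\delta H
$$
which avoids $z$. Then $A'=P-K_Z-\Delta-Q$ is ample, and so is $A_Y=p_1^*A'+p_2^*H_T-\varepsilon S$ for small $\varepsilon>0$. We apply Section~\ref{sec:lift} to $(Y,S,E_S,A_Y)$. We let $\Lambda_Y$ be generated by $S$ and enough divisors pulled back from $Z$ and $T$, and $\Lambda_S$ by the components of $E_S$, $p_1^*P|_S$ and $R$. We claim that
$$
d=(p_1^*P-S+p_2^*H_2,\ p_1^*P|_S+R)\in\overline\Amp
$$
lies in $\overline\Pi$. If not, take $h$ as in Proposition~\ref{prop:key}, and put
$$
\rho=h(S,0),\qquad b=h(p_1^*P,p_1^*P|_S)+h(0,R)+h(p_2^*H_2,0)\geqslant0 .
$$
Then $h(d)=b-\rho<0$. On the other hand,
$$
\xi=(p_1^*\Delta,E_S)+(X,0)-(p_1^*P,0)-\bigl(p_2^*(K_T+H_T+H_1),0\bigr)+(2+\varepsilon)(S,0).
$$
The first summand is a non-negative combination of free points, and $h(X,0)\geqslant-h(0,R)$. Hence $h(\xi)\geqslant2\rho-b>\rho>0$. This contradicts Proposition~\ref{prop:key}(ii) for $x=(S,0)$, and the claim follows.

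\smallskip
\emph{Step 2: a volume bound.} Take a liftable point near $d$, with first component $L=p_1^*L_Z-\ell S+p_2^*L_T$. We may assume that $\ell\geqslant1/2$ and that $(1+\lambda)(D+H/i)-L_Z$ is big.

For divisible $a$ the system $|aL|$ has no base point on the part of $S$ over $z$. So its sections, viewed on $Z\times T$, vanish to order $a\ell$ along the graph and have no other common zeros near $(z,t)$. Restrict them to $T'\times\{t\}$. We obtain $e$ members of $|aL_Z|$ whose restrictions to $T'$ meet at $z$ in an isolated point of multiplicity at least $(a\ell)^e$. The big divisor $(1+\lambda)(D+H/i)-L_Z$ has sections not vanishing at $z$. Isolated intersections give a lower bound for the self-intersection of a base point free system \cite[\S12.2]{Ful98}. Therefore
$$
M_i^e\cdot T'\geqslant(2+2\lambda)^{-e}
$$
once $m_i$ is sufficiently divisible. We now replace each $m_i$ by such a multiple, keeping $\lambda$ fixed. Lemma~\ref{lem:descend} remains valid for the new sequence.

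\smallskip
\emph{Step 3: conclusion.} By Lemma~\ref{lem:descend}(iii) the numbers $\Gamma_i^e$ are bounded below by a positive constant. By Lemma~\ref{lem:descend}(i) the degrees $\Gamma_i\cdot H_T^{e-1}$ are bounded. So a fixed multiple of $H_T$ exceeds every $\Gamma_i$ by a pseudo-effective class, and the numbers $\Gamma_i^{e-1}\cdot H_T$ are bounded as well. Siu's criterion \cite[Thm.~2.2.15]{Laz04} gives $c>0$ such that all $\Gamma_i-cH_T$ are big.

By Lemma~\ref{lem:descend}(ii), the class $P_\sigma(D)-cf^*H_T$ is thus a limit of classes of effective divisors which are vertical over $T$. Every vertical prime divisor is contained in a member of some $f^*|aH_T|$. Hence $f^*H_T$ is an interior point of the cone of effective vertical classes, inside the span of this cone. It follows that $P_\sigma(D)$ lies in this cone, and $D=P_\sigma(D)+N_\sigma(D)$ is numerically effective.
\end{proof}

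\section{Witt vector cohomology of non-klt loci}\label{sec:main}

We can now combine Theorems~\ref{thm:ext} and~\ref{thm:nv}. We first treat Fano subpairs, for which the induction works, and then deduce the statements for pairs.

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:sub}
Assume \Res{n}. Let $(Z,\Theta)$ be a Fano subpair of dimension $n$ such that $D(\Theta)$ is not pseudo-effective. Then $\HH^*_c(Z\setminus N(\Theta))=0$.
\end{theorem}
\begin{proof}
We use induction on $n$. For $n=0$ the hypothesis is never satisfied.

\smallskip
\emph{Step 1: moving the boundary.} Let $(Z,\Theta_s)$, $0\leqslant s\leqslant1$, be a line segment of Fano subpairs of dimension $n$, supported on one snc divisor, such that no $D(\Theta_s)$ is pseudo-effective. We claim that the groups $\HH^*_c(Z\setminus N(\Theta_s))$ for $s=0$ and $s=1$ are isomorphic.

Add to all $\Theta_s$ the same small general effective divisor with this support. This changes neither $N(\Theta_0)$ nor $N(\Theta_1)$. Now a coefficient equals $1$ only for finitely many $s\in(0,1)$, and only one coefficient at a time.

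Let $S$ be the component concerned at such a value $s$, and put $\Theta_S=(\Theta_s-S)|_S$. By Theorem~\ref{thm:ext} the divisor $D(\Theta_S)=D(\Theta_s)|_S$ is not pseudo-effective. By induction $\HH^*_c(S\setminus N(\Theta_S))=0$. The complements of the non-klt divisors just before and just after $s$ differ exactly by the closed subset $S\setminus N(\Theta_S)$. The claim follows from (W1).

\smallskip
\emph{Step 2: choice of a direction.} Let $(Z,\Theta)$ be as in the theorem, and put $N=N(\Theta)$ and $A=-(K_Z+\Theta)$. After increasing the coefficients along $N$ slightly, we have $\Supp\Theta^\sharp=N$. There is a $\tau>0$ such that
$$
D(\Theta)+\tau A=K_Z+\overline\Theta+(1+\tau)A
$$
lies on the boundary of the pseudo-effective cone. By Theorem~\ref{thm:nv} it is numerically equivalent to an effective divisor $G$. Let $\alpha\neq0$ be a linear form which is non-negative on this cone and vanishes at $G$. Then $\alpha$ vanishes on every component of $G$, and $\alpha(D(\Theta))=-\tau\alpha(A)<0$.

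The divisor $\Theta^\sharp+G-\Theta^-\equiv\tau A$ is ample. Increasing its coefficients slightly, we find an ample $\QQ$-divisor
$$
\Gamma\geqslant(1+\delta)\Theta^\sharp+G-\Theta^-,\qquad\delta>0,
$$
whose positive part is supported on $N\cup\Supp G$.

Let $\pi\colon Z'\to Z$ be a sequence of permissible blow-ups after which $\Theta$ and $\Gamma$ are supported on the snc boundary. Blowing up strata, we may also assume that the positive part $M$ and the negative part of $\pi^*\Gamma$ are disjoint. Then $M$ is big. It is also semi-ample, because the sections of multiples of $\pi^*\Gamma$ have no common zeros on $\Supp M$.

Write $K_{Z'}+\Theta'=\pi^*(K_Z+\Theta)$, and let $E$ be a component of $N(\Theta')$. Its centre lies in $N$, so $\ord_E\Theta^\sharp>0$. Since $(Z,\overline\Theta)$ is log canonical, we also have $\ord_E(\Theta^\sharp-\Theta^-)\geqslant0$. Hence $\ord_E\Gamma>0$, which shows that $N(\Theta')\subset\Supp M$.

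\smallskip
\emph{Step 3: enlarging the non-klt locus.} Choose a small effective exceptional divisor $F$ such that $\pi^*A-F$ is ample and $\Theta_0=\Theta'+F$ satisfies $N(\Theta_0)=N(\Theta')$. For a large integer $\lambda$ we have $N(\Theta_0+\lambda\pi^*\Gamma)=\Supp M$. Let $A''$ be a small ample $\QQ$-divisor on $Z'$, and let $B\sim_\QQ\lambda\pi^*\Gamma+A''$ be a positive multiple of a general very ample divisor. Put
$$
\Theta_s=\Theta_0+s(\lambda\pi^*\Gamma-B),\qquad0\leqslant s\leqslant1 .
$$
These are Fano subpairs, $N(\Theta_1)=\Supp M$, and
$$
D(\Theta_s)\equiv K_{Z'}+\overline{\Theta_s}+\pi^*A-F+sA'' .
$$
Along this path a non-exceptional coefficient increases only on $N\cup\Supp G$, and on $N$ its truncation is already $1$. As $\alpha$ vanishes on the components of $G$, we get
$$
\alpha(\pi_*D(\Theta_s))\leqslant\alpha(D(\Theta))+\alpha(\pi_*A'')<0 .
$$
So no $D(\Theta_s)$ is pseudo-effective. Lemma~\ref{lem:blowup} and Step~1 give
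$$
\HH^*_c(Z\setminus N)\cong\HH^*_c(Z'\setminus N(\Theta_0))\cong\HH^*_c(Z'\setminus\Supp M).
$$
The last groups vanish in degrees $<n$ by (W3), in degree $n$ by Lemma~\ref{lem:top}, and in higher degrees for reasons of dimension.
\end{proof}

Let $(X,\Delta)$ be a pair, $f\colon X\to T$ a morphism with $f_*\OO_X=\OO_T$, and $t\in T$ a closed point. If $\dim T>0$, we call a log resolution $Y\to X$ {\bf adapted to $t$} if $\m_t\OO_Y=\OO_Y(-F)$ for a divisor $F$ such that $\Supp F\cup\Supp\Delta_Y$ is snc. If $T$ is a point, every log resolution counts as adapted. Adapted resolutions exist under \Res{n}.

\begin{theorem}\label{thm:main}
Assume \Res{n}, let $\dim X=n$, and suppose that $-(K_X+\Delta)$ is $f$-nef and $f$-big. Let $Y\to X$ be a log resolution adapted to $t$, let $E\subset Y$ be the reduced fibre over $t$, and put $N=N(\Delta_Y)$.
\begin{enumerate}
\item If $E\cap N\neq\emptyset$, then $\HH^i(E)\to\HH^i(E\cap N)$ is an isomorphism for all $i$.
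\item If $E\cap N=\emptyset$, then there is a component $S$ of $E$ such that $\HH^i(E)\to\HH^i(S)$ is injective for all $i$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (W1), assertion (i) means that $\HH^*_c(E\setminus N)=0$. By Lemma~\ref{lem:blowup} it suffices to prove both assertions after permissible blow-ups. Let $g\colon Y\to T$ be the composite map. By Kodaira's lemma we may then increase $\Delta_Y$ slightly to a divisor $\Theta$ with snc support such that $-(K_Y+\Theta)$ is $g$-ample and $N(\Theta)=\Supp\Theta^\sharp=N$. Note that $\Theta^-$ is exceptional over $X$.

We will use the following observation. Let $P\geqslant0$ be exceptional over $X$, let $P'\geqslant0$ have no component in common with $P$, and let $L$ be a nef Cartier divisor on $T$ times a real number $\geqslant0$. If $D=g^*L+P-P'$ is pseudo-effective, then
\begin{equation}\label{eq:psi}
P_\sigma(D)=g^*L-\Psi,\qquad\text{where }\Psi:=N_\sigma(D)-P+P'\geqslant P'.
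\end{equation}
Indeed, ($\sigma$4) and ($\sigma$1) give $P\leqslant N_\sigma(g^*L+P)\leqslant N_\sigma(D)+P'$, so that $P\leqslant N_\sigma(D)$.

Suppose first that $T$ is a point. Then (ii) is trivial. In case (i) we have $\Theta^\sharp\neq0$. If $D(\Theta)$ were pseudo-effective, then \eqref{eq:psi} with $L=0$ would contradict ($\sigma$2). So Theorem~\ref{thm:sub} applies.

Now let $\dim T>0$. We may choose $\Theta$ so that $\Supp\Theta\cup E$ is snc and the coefficients of $\Theta+\lambda F$ along $E$ pass through $1$ at pairwise distinct values of $\lambda$. Let $H$ be a general very ample divisor on $T$, so that $t\notin H$ and $g^*H-F$ is nef. For a large constant $a$ put
$$
\Theta_\lambda=\Theta+\lambda F-(\lambda+a)g^*H,\qquad\lambda\geqslant0 .
$$
Then $-(K_Y+\Theta_\lambda)$ is ample, and $\Theta_\lambda$ has snc support near $E$. As $\lambda$ grows, the components of $E$ enter $N(\Theta_\lambda)$ one at a time.

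Suppose that $S$ enters at $\lambda$ and that $\Theta_\lambda^\sharp$ already meets $E$. We claim that $D(\Theta_\lambda)|_S$ is not pseudo-effective. Otherwise $D=D(\Theta_\lambda)$ is pseudo-effective and $\sigma_S(D)=0$, by Theorem~\ref{thm:ext}. Apply \eqref{eq:psi} with $P'=\Theta_\lambda^\sharp$. The effective divisor $\Psi$ meets $E$ and does not contain $S$. If $E'$ is a component of $E$ not contained in $\Psi$, then $-\Psi|_{E'}\equiv P_\sigma(D)|_{E'}$ is pseudo-effective by ($\sigma$2), so $E'$ misses $\Psi$. Since $E$ is connected, all of $E$ misses $\Psi$. This contradiction proves the claim.

By Theorem~\ref{thm:sub} on $S$, the entry of $S$ therefore does not change $\HH^*_c(E\setminus N(\Theta_\lambda))$. For $\lambda\gg0$ these groups are zero. In case (i) the claim applies to every step, so $\HH^*_c(E\setminus N)=0$. In case (ii) it applies to every step after the first component $S$ has entered, so $\HH^*_c(E\setminus S)=0$.
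\end{proof}

\subsection{Connectedness and some consequences}

In this subsection $X$ has dimension $n$ and we assume \Res{n}. All statements are thus unconditional for threefolds, including those in characteristic $2$, $3$ and $5$.

\begin{corollary}\label{cor:conn}
Let $(X,\Delta)$ be a pair and $f\colon X\to T$ a morphism with $f_*\OO_X=\OO_T$. If $-(K_X+\Delta)$ is $f$-nef and $f$-big, then $\Nklt(X,\Delta)\cap f^{-1}(t)$ is empty or connected for every closed point $t\in T$.
\end{corollary}
\begin{proof}
This set is the image of $E\cap N$. The dimension of $\HH^0$ is the number of connected components, and $E$ is connected. Now apply Theorem~\ref{thm:main}(i).
\end{proof}

\begin{corollary}
Let $(X,S+B)$ be a pair, where $S$ is a prime divisor not contained in the support of $B\geqslant0$, and let $S^\nu$ be the normalisation of $S$. Then $(X,S+B)$ is plt near $S$ if and only if $(S^\nu,\operatorname{Diff}(B))$ is klt. In this case $S^\nu\to S$ is a universal homeomorphism.
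\end{corollary}
\begin{proof}
Let $\widetilde S$ be the strict transform of $S$ on a log resolution adapted to a point $x\in S$, for $f=\mathrm{id}$. By adjunction, $(S^\nu,\operatorname{Diff}(B))$ is klt if and only if $\widetilde S$ meets no other component of $N$. This holds if the pair is plt near $S$. Conversely, if it holds, then the connected set $E\cap N$ lies in $\widetilde S$, so the pair is plt near $x$. Moreover the fibre of $\widetilde S\to S$ over $x$ is then connected. Hence the finite map $S^\nu\to S$ is bijective on closed points.
\end{proof}

\begin{corollary}
Let $(X,\Delta)$ be klt near a closed point $x$, and let $E$ be the fibre over $x$ of a log resolution adapted to $x$. If $n>0$, the dual complex of $E$ has the rational cohomology of a point.
\end{corollary}
\begin{proof}
Consider the Mayer--Vietoris spectral sequence for the rigid cohomology of $E$. Its bottom row is the cochain complex of the dual complex, and has slope $0$. The spectral sequence degenerates at $E_2$ by weights \cite{Nkk12}. So by (W2) the cohomology of the dual complex, with coefficients in $W(k)[1/p]$, injects into $\HH^*(E)$. Its classes of positive degree vanish on every component of $E$. They are zero by Theorem~\ref{thm:main}(ii) for $f=\mathrm{id}$.
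\end{proof}

\begin{corollary}
Let $(X,\Delta)$ be a geometrically integral pair over $\mathbf F_q$ which is not klt, with $-(K_X+\Delta)$ nef and big. For every log resolution $Y\to X$, the number of $\mathbf F_q$-points of $Y\setminus N(\Delta_Y)$ is divisible by $q$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}(i) and (W2), the compactly supported rigid cohomology of $Y\setminus N(\Delta_Y)$ has all slopes at least $1$. The claim follows from the trace formula.
\end{proof}

\begin{remark}\label{rem:klt}
One expects that $\HH^i(E)=0$ for all $i>0$ over a klt point. This is part of the Witt-rationality of klt singularities, for which partial results in arbitrary dimension are obtained in \cite{BKR25}. We have not proved it. The proof of Theorem~\ref{thm:main}(ii) identifies $\HH^*(E)$ with the cohomology of one smooth projective variety, the first component to enter. What remains is to show that the higher Witt vector cohomology of this variety vanishes.
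\end{remark}

\begin{thebibliography}{BCHM10}

\bibitem[Bau25]{Bau25} \textsc{J.~Baudin}: \textit{A Grauert--Riemenschneider vanishing theorem for Witt canonical sheaves}. arXiv:2506.14647, (2025).

\bibitem[BKR25]{BKR25} \textsc{J.~Baudin, T.~Kawakami and L.~R\"osler}: \textit{On Grauert--Riemenschneider vanishing for Cohen--Macaulay schemes of klt type}. arXiv:2506.21381, (2025).

\bibitem[BCE02]{BCE02} \textsc{T.~Bauer et al.}: \textit{A reduction map for nef line bundles}. In: Complex geometry (G\"ottingen, 2000), Springer, (2002).

\bibitem[BBE07]{BBE07} \textsc{P.~Berthelot, S.~Bloch and H.~Esnault}: \textit{On Witt vector cohomology for singular varieties}. Compos. Math. 143, (2007).

\bibitem[BS17]{BS17} \textsc{B.~Bhatt and P.~Scholze}: \textit{Projectivity of the Witt vector affine Grassmannian}. Invent. Math. 209, (2017).

\bibitem[Bir16]{Bir16} \textsc{C.~Birkar}: \textit{Existence of flips and minimal models for 3-folds in char $p$}. Ann. Sci. \'Ec. Norm. Sup\'er. 49, (2016).

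\bibitem[BCHM10]{BCHM10} \textsc{C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan}: \textit{Existence of minimal models for varieties of log general type}. J. Amer. Math. Soc. 23, (2010).

\bibitem[CL12]{CL12} \textsc{P.~Cascini and V.~Lazi\'c}: \textit{New outlook on the minimal model program, I}. Duke Math. J. 161, (2012).

\bibitem[CT19]{CT19} \textsc{P.~Cascini and H.~Tanaka}: \textit{Purely log terminal threefolds with non-normal centres in characteristic two}. Amer. J. Math. 141, (2019).

\bibitem[CTX15]{CTX15} \textsc{P.~Cascini, H.~Tanaka and C.~Xu}: \textit{On base point freeness in positive characteristic}. Ann. Sci. \'Ec. Norm. Sup\'er. 48, (2015).

\bibitem[CJS20]{CJS20} \textsc{V.~Cossart, U.~Jannsen and S.~Saito}: \textit{Desingularization: invariants and strategy}. Lecture Notes in Math. 2270, Springer, (2020).

\bibitem[CP09]{CP09} \textsc{V.~Cossart and O.~Piltant}: \textit{Resolution of singularities of threefolds in positive characteristic I, II}. J. Algebra 320, (2008), and 321, (2009).

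\bibitem[dFKX17]{dFKX17} \textsc{T.~de~Fernex, J.~Koll\'ar and C.~Xu}: \textit{The dual complex of singularities}. Adv. Stud. Pure Math. 74, (2017).

\bibitem[EM17]{EM19} \textsc{V.~Ertl and L.~E.~Miller}: \textit{Witt differentials in the h-topology}. arXiv preprint, (2017).

\bibitem[FW24]{FW24} \textsc{S.~Filipazzi and J.~Waldron}: \textit{Connectedness principle for 3-folds in characteristic $p>5$}. Michigan Math. J. 74, (2024).

\bibitem[Fuj83]{Fuj83} \textsc{T.~Fujita}: \textit{Vanishing theorems for semipositive line bundles}. Lecture Notes in Math. 1016, Springer, (1983).

\bibitem[Ful98]{Ful98} \textsc{W.~Fulton}: \textit{Intersection theory}. Second edition, Springer, (1998).

\bibitem[HM07]{HM07} \textsc{C.~Hacon and J.~McKernan}: \textit{On Shokurov's rational connectedness conjecture}. Duke Math. J. 138, (2007).

\bibitem[HW22]{HW22} \textsc{C.~Hacon and J.~Witaszek}: \textit{On the relative minimal model program for threefolds in low characteristics}. Peking Math. J. 5, (2022).

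\bibitem[HW23]{HW23} \textsc{C.~Hacon and J.~Witaszek}: \textit{On the relative minimal model program for fourfolds in positive and mixed characteristic}. Forum Math. Pi 11, (2023).

\bibitem[Kol92]{Kol92} \textsc{J.~Koll\'ar et al.}: \textit{Flips and abundance for algebraic threefolds}. Ast\'erisque 211, (1992).

\bibitem[Laz04]{Laz04} \textsc{R.~Lazarsfeld}: \textit{Positivity in algebraic geometry I}. Springer, (2004).

\bibitem[Leh15]{Leh15} \textsc{B.~Lehmann}: \textit{Numerical triviality and pseudo-effective divisors}. J. Reine Angew. Math. 708, (2015).

\bibitem[Mus13]{Mus13} \textsc{M.~Musta\c{t}\u{a}}: \textit{The non-nef locus in positive characteristic}. Clay Math. Proc. 18, (2013).

\bibitem[Nkm21]{Nkm21} \textsc{Y.~Nakamura}: \textit{Dual complex of log Fano pairs and its application to Witt vector cohomology}. Int. Math. Res. Not., (2021).

\bibitem[NT20]{NT20} \textsc{Y.~Nakamura and H.~Tanaka}: \textit{A Witt Nadel vanishing theorem for threefolds}. Compos. Math. 156, (2020).

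\bibitem[Nak04]{Nak04} \textsc{N.~Nakayama}: \textit{Zariski-decomposition and abundance}. MSJ Memoirs 14, (2004).

\bibitem[Nkk12]{Nkk12} \textsc{Y.~Nakkajima}: \textit{Weight filtration and slope filtration on the rigid cohomology of a variety in characteristic $p>0$}. M\'em. Soc. Math. Fr. 130--131, (2012).

\bibitem[P\u{a}u12]{Pau12} \textsc{M.~P\u{a}un}: \textit{Relative critical exponents, non-vanishing and metrics with minimal singularities}. Invent. Math. 187, (2012).

\bibitem[Sch14]{Sch14} \textsc{K.~Schwede}: \textit{A canonical linear system associated to adjoint divisors in characteristic $p>0$}. J. Reine Angew. Math. 696, (2014).

\bibitem[Sho92]{Sho92} \textsc{V.~V.~Shokurov}: \textit{Three-dimensional log perestroikas}. Izv. Ross. Akad. Nauk Ser. Mat. 56, (1992).

\bibitem[Sho03]{Sho03} \textsc{V.~V.~Shokurov}: \textit{Prelimiting flips}. Proc. Steklov Inst. Math. 240, (2003).

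\bibitem[Siu98]{Siu98} \textsc{Y.-T.~Siu}: \textit{Invariance of plurigenera}. Invent. Math. 134, (1998).

\end{thebibliography}
\end{document}
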